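\documentclass[12pt, a4paper, reqno, english]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\e}{\mathrm e}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title[Weyl sums and nilsequences]{Weyl sums and nilsequences with multiplicative coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a real polynomial $P(n)=\alpha_1n+\dots+\alpha_dn^d$, put
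$H=\min_{q\geq1}(q+\max_jx^j\|q\alpha_j\|)$. We prove that every $1$-bounded multiplicative function $f$ satisfies
\[
 \sum_{n\leq x}f(n)\e(P(n))\ll_d\frac{x}{H^{1/(d+1)}}+\frac{x}{\log x}.
\]
The exponent $1/(d+1)$ is optimal in every degree. The case $d=1$ is the folklore conjecture recently proved by Gou and by Robles. More generally, we show that twisted Dirichlet characters, modified at the primes dividing the modulus, maximize the correlation with any nilsequence, up to a factor $1+o(1)$ and an error $O(x/\log x)$. The full saving in Hal\'asz's theorem holds relative to this maximum. The main new ingredients are a bilinear inequality with constant $1$ and an approximation of nilsequences along the primes with no logarithmic loss.
\end{abstract}

\maketitle

\section{Introduction}

Let $\U$ be the closed unit disc and $\e(z):=e^{2\pi iz}$. For a multiplicative function $f:\N\to\U$, a bounded sequence $a$ and $x\geq3$, put
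\[
 S(f,a):=\sum_{n\leq x}f(n)a(n),\qquad \mathcal S(a):=\sup_f|S(f,a)|.
\]
One would like to know the size of $\mathcal S(a)$, and which functions $f$ come close to it.

For $a\equiv1$ the second question is answered by Hal\'asz's theorem \cite{Halasz,GHS}. The case $a(n)=\e(n\alpha)$ goes back to Daboussi and Delange \cite{DD} and Montgomery and Vaughan \cite{MV}. Their work led to the folklore conjecture that
\begin{equation}\label{eq:folklore}
 \sum_{n\leq x}f(n)\e(n\alpha)\ll\frac x{\sqrt q}+\frac x{\log x}
\end{equation}
if $\alpha$ is within $1/(qx)$ of a reduced fraction with denominator $q\leq x/(\log x)^{2+\varepsilon}$. Gou \cite{Gou1} proved the logarithmically weighted version, conjectured by Granville and Lamzouri \cite{GL}, with the optimal constant $4/\sqrt6$. The bound \eqref{eq:folklore} itself was proved by Robles \cite{Robles} and, with the same optimal constant, by Gou \cite{Gou2}. The functions with a large sum were described by de la Bret\`eche and Granville \cite{BG} on the major arcs, and in \cite{GL} on the minor arcs.

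Much less is known for polynomial phases and nilsequences, which replace $\e(n\alpha)$ in higher order Fourier analysis. Frantzikinakis and Host \cite{FH} proved a qualitative decorrelation theorem for equidistributed nilsequences. Matthiesen \cite{Matthiesen} and He and Wang \cite{HW} obtained quantitative results after removing the major arc contribution. Bordignon, Bortolotto and Kerr \cite{BBK} extended the Montgomery--Vaughan bound to Weyl sums, saving a small power of the denominator. To our knowledge, the analogue of \eqref{eq:folklore} with the correct exponent was not known in any degree $d\geq2$.

Let $P(X)=\sum_{j=1}^d\alpha_jX^j$, and define its \emph{height} at scale $x$ by
\begin{equation}\label{eq:height}
 H:=\min_{q\geq1}\Big(q+\max_{1\leq j\leq d}x^j\|q\alpha_j\|\Big),
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. Our first result gives this analogue in every degree.

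\begin{thm}\label{thm:weyl}
For every multiplicative $f:\N\to\U$ we have
\begin{equation}\label{eq:weyl}
 \sum_{n\leq x}f(n)\e(P(n))\ll_d\frac{x}{H^{1/(d+1)}}+\frac x{\log x}.
\end{equation}
If $P(X)=\alpha X^d$ with $d\geq3$, the exponent $1/(d+1)$ may be replaced by $1/d$. Neither exponent can be increased, and the term $x/\log x$ cannot be reduced.
\end{thm}

Partial summation extends the bound of \cite{Gou1}, in order of magnitude, to all degrees.

\begin{cor}\label{cor:log}
Suppose that $|\alpha_j-u_j/q|\leq1/(qx^j)$ for all $j$, where $(u_1,\dots,u_d,q)=1$ and $q\leq x$. Then, for every multiplicative $f:\N\to\U$,
\[
 \sum_{n\leq x}\frac{f(n)}n\e(P(n))\ll_d\frac{\log x}{q^{1/(d+1)}}+\log q.
\]
\end{cor}

Theorem~\ref{thm:weyl} comes from a principle valid for all nilsequences. We use the terminology of Green and Tao \cite{GT1}. A \emph{nilsequence} is a sequence $a(n)=F(g(n)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold, $g$ is a polynomial sequence, and $F:G/\Gamma\to\U$ is Lipschitz. It has \emph{complexity} at most $W$ if $G/\Gamma$ has a $W$-rational Mal'cev basis adapted to the filtration and $\|F\|_{\rm Lip}\leq W$. No condition is placed on $g$. In particular, $\e(P(n))$ has bounded complexity.

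For a Dirichlet character $\chi\pmod r$ and $t\in\R$, define a multiplicative function $f_{\chi,t}$ and a distance $M_{\chi,t}$ by
\[
 f_{\chi,t}(p^j):=\begin{cases}f(p^j),&p\mid r,\\ \chi(p^j)p^{ijt},&p\nmid r,\end{cases}
 \qquad
 M_{\chi,t}:=\sum_{\substack{p\leq x\\p\nmid r}}\frac{1-\operatorname{Re}f(p)\overline{\chi}(p)p^{-it}}p.
\]
Our main result says that $f$ cannot do better than these modified characters.

\begin{thm}\label{thm:main}
For every $D\geq2$ there is $A=A(D)$ with the following property. Let $a$ be a nilsequence of degree, dimension and complexity at most $D$. There is an integer $q\leq(\log x)^A$, depending only on $a$ and $x$, such that every multiplicative $f:\N\to\U$ satisfies
\begin{equation}\label{eq:main}
 |S(f,a)|\leq\bigg(1+O_D\Big(\frac1{\sqrt{\log x}}\Big)\bigg)\max_{\chi,t}|S(f_{\chi,t},a)|+O_D\Big(\frac x{\log x}\Big).
\end{equation}
Here $\chi$ runs over the characters whose modulus divides $q$, and $|t|\leq(\log x)^A$.
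\end{thm}

For polynomial phases the maximum can be evaluated. Let $q$ attain the minimum in \eqref{eq:height}; we call it the \emph{denominator} of $P$. Write $\alpha_j=u_j/q+\beta_j$ with $q|\beta_j|=\|q\alpha_j\|$, and put $P_0(X):=\sum_j u_jX^j/q$ and $P_1:=P-P_0$. Define
\[
 \mathfrak I:=\sup_{t\in\R}\bigg|\int_0^1s^{it}\e(P_1(xs))\,\d s\bigg|,\qquad
 \mathfrak G:=\max_{\chi\bmod q}\sum_{\ell\mid q^\infty}\frac1{\ell q}\bigg|\sum_{c\bmod q}\chi(c)\e(P_0(\ell c))\bigg|,
\]
where $\ell\mid q^\infty$ means that $\ell$ divides a power of $q$.

\begin{cor}\label{cor:asymptotic}
For $a(n)=\e(P(n))$ we have
\[
 \mathcal S(a)=\bigg(1+O_d\Big(\frac1{\sqrt{\log x}}\Big)\bigg)\mathfrak I\mathfrak G\,x+O_d\Big(\frac x{\log x}\Big),
 \qquad
 \mathcal S(a)\asymp_d\mathfrak I\mathfrak G\,x+\frac x{\log x}.
\]
\end{cor}

This determines the order of $\mathcal S(a)$ for every polynomial. When $d=1$ we have $\mathfrak G\leq4/\sqrt{6q}$ by \cite[Lemma~4.2]{Gou1}, and we recover Gou's constant.

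We also describe the functions for which the sum is large.

\begin{thm}\label{thm:halasz}
In the setting of Theorem~\ref{thm:main}, put $M:=\min_{\chi,t}M_{\chi,t}$. Then
\begin{align}
 S(f,a)&\ll_D(1+M)e^{-M}\max_{\chi,t}|S(f_{\chi,t},a)|+\frac x{\log x},\label{eq:halasz}\\
 S(f,a)&\ll_D\max_{\chi,t}e^{-M_{\chi,t}/3}|S(f_{\chi,t},a)|+\frac x{\log x}.\label{eq:pointwise}
\end{align}
Moreover, there is $c_0=c_0(D)>0$ such that, for $2\leq K\leq\sqrt{\log x}$,
\begin{equation}\label{eq:inverse}
\begin{aligned}
 S(f,a)={}&\sum_{m<K}f(m)\sum_{x/K<p\leq x/m}f(p)a(mp)\\
 &+O_D\bigg(\big((1+M)e^{-M}+K^{-c_0}\big)\Big(\mathcal S(a)+\frac x{\log x}\Big)\bigg).
\end{aligned}
\end{equation}
\end{thm}

For $a\equiv1$ we may take $q=1$. Then \eqref{eq:halasz} is Hal\'asz's theorem, in which the factor $(1+M)e^{-M}$ is known to be optimal; see \cite{GS}. For $a(n)=\e(P(n))$ it multiplies the first term of \eqref{eq:weyl} by $(1+M)e^{-M}$. By \eqref{eq:inverse}, a Weyl sum can have the maximal order $\mathcal S(a)$ for only two reasons. Either $f$ pretends to be $\chi(n)n^{it}$, or $f(p)$ correlates with $\e(-P(mp))$ on primes $p\asymp x$ for some bounded $m$. This extends the dichotomy of \cite{BG,GL} to every degree and every height.

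\subsection{Structure of the proof}

Following \cite{MV}, we write $S(f,a)\log x$ as a sum over products $mp$. We group the terms according to the size of $\min(p,x/p)$, and in each group we replace $a$ by a sequence that is nearly periodic modulo some $r$. Both $r$ and the saving in the error are small powers of $\min(p,x/p)$, even when this quantity is bounded. The absence of any factor $\log x$ here is what leads to the error term $x/\log x$. The approximation is stated in Section~\ref{sec:reductions} and proved in Section~\ref{sec:nil}, using the equidistribution theory of Green and Tao \cite{GT1,GT2}. Matthiesen \cite{Matthiesen} had earlier combined this theory with the method of \cite{MV}.

As in \cite{Gou1,Robles}, we write $m=\ell k$ with $\ell\mid r^\infty$ and $(k,r)=1$, and keep the sum over $\ell$ with the phase. In Section~\ref{sec:bilinear} we regard the remaining sum over $k$ and $p$ as a convolution on $(\Z/r\Z)^\times\times\R$. The Fourier transform of its kernel is essentially $(r/\phi(r))S(f_{\chi,t},a)$. On this group the integers $k$ have density $\phi(r)/r$ and the weighted primes have density $1$. Plancherel's theorem therefore gives the constant $1$, without any evaluation of the kernel.

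In Section~\ref{sec:halasz} we insert the mean square argument from the proof of Hal\'asz's theorem (see \cite{GHS,GS}) into this convolution. We estimate $\mathfrak I$ and $\mathfrak G$ in Section~\ref{sec:local}, and deduce the results in Section~\ref{sec:completion}. Since we use the Siegel--Walfisz theorem, the implied constants are ineffective.

\section{Preliminary reductions}\label{sec:reductions}

Put $L:=\log x$. Implied constants may depend on $D$ or $d$, and we may assume that $x$ is large. We set $a(n)=0$ for $n>x$. For any $K\geq1$, the formula $\log n=\sum_{p^j\Vert n}j\log p$ gives
\begin{equation}\label{eq:identity}
\begin{aligned}
 L\,S(f,a)={}&\sum_{p>K}f(p)\log p\sum_mf(m)a(mp)+\sum_nf(n)a(n)\log\frac xn\\
 &+\sum_{p,\ j\geq1}\gamma(p^j)\sum_{n:\ p^j\Vert n}f(n/p^j)a(n),
\end{aligned}
\end{equation}
where $\gamma(p^j):=(jf(p^j)-\one_{p>K}f(p^{j-1})f(p))\log p$. Note that $\gamma(p)=0$ for $p>K$. Define
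\[
 \Sigma(v,v'):=\sum_{v\leq\log(x/p)<v'}f(p)\log p\sum_mf(m)a(mp).
\]
Trivially $\Sigma(v,v')\ll x(v'-v+1)$. Taking $K=1$ in \eqref{eq:identity}, we get
\begin{equation}\label{eq:MV}
 L\,S(f,a)=\Sigma(0,L)+O(x).
\end{equation}
We will often use the crude bounds
\begin{equation}\label{eq:rankin}
 \sum_{\ell\mid r^\infty}\frac1{\sqrt\ell}\ll r,\qquad
 \sum_{\ell\mid r^\infty,\ \ell>X}\frac1\ell\ll\frac r{\sqrt X}.
\end{equation}

We say that a finitely supported sequence $b:\N\to\U$ has \emph{level $V$ modulo $r$} if
\[
 r\leq V\qquad\text{and}\qquad\sum_{n\geq1}|b(n+r)-b(n)|\leq V.
\]
The next proposition contains everything that we need about nilsequences.

\begin{prop}\label{prop:approx}
There is $C=C(D)\geq D+1$ with the following property. Let $a$ be as in Theorem~\ref{thm:main} and let $2\leq R\leq L^4$. Then there are $V\in[R,R^C]$, a modulus $r$, and a sequence $b$ of level $V$ modulo $r$, supported on $[1,x]$, such that
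\begin{equation}\label{eq:typeI}
 S(f_{\chi,t},a-b)\ll x/R
\end{equation}
for all $f$, all $\chi\pmod r$ and $|t|\leq V^2$, and
\begin{equation}\label{eq:typeII}
 \sum_{p\leq N}\log p\,\bigg|\sum_{m\leq2x/N}\alpha(m)(a-b)(mp)\bigg|\ll\frac xR
\end{equation}
whenever $R^C\leq N\leq x/R^C$ and $|\alpha(m)|\leq1$.

If $a(n)=\e(P(n))$, then $r$ is either $1$ or the denominator of $P$, and $b=0$ when $H>R^C$.
\end{prop}

We apply this once for each $R$ in
\[
 \mathcal R:=\{2,4,16,256,\dots\}\cap[2,L^4],
\]
where each element is the square of the previous one. The largest element $R_*$ exceeds $L^2$. Let $q$ be the least common multiple of the resulting moduli, so that $q\leq L^{8C}$. If $a(n)=\e(P(n))$ and $H\leq L^{4C}$, we instead let $q$ be the denominator of $P$, which is a multiple of all these moduli. We take $A:=8C+4$, and write
\[
 \Delta:=\max_{\chi,t}|S(f_{\chi,t},a)|,\qquad U_R:=100C\log R,\qquad y:=U_{R_*}\asymp\log L.
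\]

\section{Nilsequences along the primes}\label{sec:nil}

In this section nilsequences are defined on all of $\Z$ and have degree and dimension $O_D(1)$. Put
\[
 \|u\|_{[N]}:=\frac1N\max_{\PP}\bigg|\sum_{n\in\PP}u(n)\bigg|,
\]
where $\PP$ runs over the arithmetic progressions in $[1,N]$. We call $u(n)=F(g(n)\Gamma)$ \emph{$(W,\eta)$-balanced on $[1,N]$} if it has complexity at most $W$, $\int F=0$, and $(g(n)\Gamma)_{n\leq N}$ is totally $\eta$-equidistributed. The last condition means that every Lipschitz function $F'$ of mean zero has average at most $\eta\|F'\|_{\rm Lip}$ in modulus along each progression in $[1,N]$ with at least $\eta N$ terms. In this case $\|u\|_{[N]}\leq W\eta$.

\begin{lem}[Green--Tao]\label{lem:GT}
There is a constant $C_0\geq1$ such that the following holds for every $B\geq1$. Let $u$ be a nilsequence of complexity at most $R$, where $R\geq2$, and let $N\geq R^{O_B(1)}$. Then there are integers $R\leq W\leq R^{O_B(1)}$ and $r\leq W$, and a partition of $[1,N]$ into $W^3$ intervals, such that on each intersection $\PP$ of one of these intervals with a class modulo $r$,
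\[
 u=c_\PP+2u_\PP+O(1/W).
\]
Here $c_\PP\in\U$ is a constant and $u_\PP$ is $(W^{C_0},W^{-B})$-balanced on $[1,N]$.
\end{lem}

\begin{proof}
This is the reduction in \cite[Section~2]{GT2}. One factorizes $g=\varepsilon g'\gamma$ by \cite[Theorem~1.19]{GT1} with $M_0=R$. The period of $\gamma(n)\Gamma$ is $r\leq W$, and freezing the $(W,N)$-smooth factor $\varepsilon$ on intervals of length $N/W^3$ costs $O(1/W)$. The Claim in \cite[Section~2]{GT2} gives the complexity and equidistribution of the remaining nilsequence. We let $c_\PP$ be its integral.
\end{proof}

There are at most $W^4$ progressions $\PP$, and $u^\sharp:=\sum_\PP c_\PP\one_\PP$ has level $2W^4$ modulo $r$. The next lemma is the Type~II argument of \cite[Section~3]{GT2}. We repeat it because we need one of the variables to be very short.

\begin{lem}\label{lem:pairs}
There is a constant $C_1$ such that the following holds. Let $0<\delta\leq1/2$, let $u$ be $(1/\delta,\delta^{C_1})$-balanced on $[1,X]$, and let $K,N\geq\delta^{-C_1}$ with $KN=2X$. Then
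\[
 \|u(m\,\cdot)\overline{u(m'\,\cdot)}\|_{[N]}\leq\delta
\]
for all but at most $\delta K^2$ pairs $m,m'\leq K$. Consequently, for every progression $\PP$ and all $|\alpha(m)|\leq1$,
\begin{equation}\label{eq:square}
 \sum_{n\leq N}\bigg|\sum_{m\leq K}\alpha(m)(\one_\PP u)(mn)\bigg|^2\leq2\delta K^2N.
\end{equation}
\end{lem}

\begin{proof}
The exponents $O(1)$ below do not depend on $C_1$. Suppose that more than $\delta K^2$ pairs fail. For each of them, $(g(mn),g(m'n))_{n\leq N}$ is not totally $\delta^{O(1)}$-equidistributed in $(G/\Gamma)^2$, since $F\otimes\overline F$ has mean zero. The quantitative Leibman theorem \cite[Theorem~2.9 and Lemma~8.4]{GT1} gives a nonzero horizontal character $(\eta_1,\eta_2)$ of size $\delta^{-O(1)}$ such that
\[
 \|\theta_jm^j+\theta_j'm'^j\|\leq\delta^{-O(1)}N^{-j}\qquad(j\geq1),
\]
where $\eta_1(g(n))=\sum_j\theta_jn^j$ and $\eta_2(g(n))=\sum_j\theta_j'n^j$.

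The same character occurs for $\delta^{O(1)}K^2$ pairs. By symmetry we may assume that $\eta_1\neq0$, and we fix an $m'$ that occurs with $\delta^{O(1)}K$ values of $m$. If $C_1$ is large, Vinogradov's lemma \cite[Lemma~2.3]{MSTT} applies to each of these polynomials in $m$. It gives a positive integer $k\leq\delta^{-O(1)}$ with $\|k\theta_j\|\leq\delta^{-O(1)}X^{-j}$ for all $j\geq1$. Thus $\e(k\eta_1(g(n)))$ is within $1/2$ of a constant of modulus $1$ for $n\leq\delta^{O(1)}X$. But $\e(k\eta_1)$ has mean zero and Lipschitz norm $\delta^{-O(1)}$. For large $C_1$ this contradicts total equidistribution.

To get \eqref{eq:square}, expand the square and note that the conditions $mn,m'n\in\PP$ restrict $n$ to a progression.
\end{proof}

We now pass from the integers to the primes without losing a logarithm.

\begin{lem}\label{lem:primes}
Let $1/\log N\leq\delta\leq1/2$, and let $u$ be a nilsequence of complexity at most $1/\delta$ with $\|u\|_{[N]}\leq\delta^2$. For every progression $\QQ\subset[1,N]$ with common difference at most $1/\delta$,
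\[
 \sum_{p\in\QQ}u(p)\log p\ll\delta N.
\]
\end{lem}

\begin{proof}
We may assume that $N$ is large. Let $R_j:=\delta^{-2^{j+1}}$ for $j\geq0$, and let $J$ be the least index with $R_J\geq(\log N)^{10}$. For $j\leq J$, let $u_j$ be the sequence $u^\sharp$ given by Lemma~\ref{lem:GT} with $R=R_j$ and a large fixed $B$. Then
\[
 \|u-u_j\|_{[N]}\ll1/R_j.
\]
If $v$ is supported on $[1,N]$ and has level $(\log N)^{O(1)}$ modulo $r$, then the Siegel--Walfisz theorem, partial summation and M\"obius inversion give
\[
 \sum_pv(p)\log p=\frac r{\phi(r)}\sum_{(n,r)=1}v(n)+O\Big(\frac N{\log^2N}\Big)
 \ll_\varepsilon r^\varepsilon\|v\|_{[N]}N+\frac N{\log^2N}.
\]
We apply this to $v=\one_\QQ(u_{j+1}-u_j)/2$, for which $r\leq R_j^{O(1)}$ and $\|v\|_{[N]}\ll1/R_j$. We also apply it to $v=\one_\QQ u_0$, which satisfies the same bounds with $j=0$. Taking $\varepsilon$ small and summing, we obtain
\[
 \sum_{p\in\QQ}u_J(p)\log p\ll N\sum_{j\leq J}\Big(R_j^{-1/2}+\frac1{\log^2N}\Big)\ll\delta N.
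\]

It remains to treat $u-u_J$. At this last stage $W\geq(\log N)^{10}$, so it suffices to show that $\sum_n\Lambda(n)v(n)\ll N/W^5$ for each $v=\one_{\PP\cap\QQ}u_\PP$. Up to an error $O(N^{1/3})$, Vaughan's identity reduces this sum to $O(\log N)$ sums
\[
 \sum_{K/2<m\leq K}\ \sum_{n\leq2N/K}\alpha(m)\beta(n)v(mn),
\]
where $K\leq2N^{2/3}$, $|\alpha(m)|\leq1$ and $\beta(n)\ll\tau(n)\log N$. Moreover, $\beta$ is monotone and $O(\log N)$ if $K<N^{1/3}$. Put $\eta:=W^{-C_0-12}$. If $K\geq\eta^{-C_1}$, such a sum is $O(\eta^{1/2}N\log^3N)$ by \eqref{eq:square} and Cauchy--Schwarz. If $K<\eta^{-C_1}$, it is $O(KW^{C_0-B}N\log N)$ by partial summation. Both bounds are acceptable when $B$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Apply Lemma~\ref{lem:GT} to $a$ on $[1,x]$, with $\max(R,D)$ in place of $R$ and a large fixed $B$. Take $b:=a^\sharp$ and $V:=2W^4$. The error $O(1/W)$ in that lemma is acceptable. It therefore suffices to prove \eqref{eq:typeI} and \eqref{eq:typeII} with $a-b$ replaced by $\one_\PP u$, where $u$ is $(W^{C_0},W^{-B})$-balanced, and with $x/R$ replaced by $x/W^5$.

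For \eqref{eq:typeI}, write $n=\ell k$ with $\ell\mid r^\infty$ and $(k,r)=1$. By \eqref{eq:rankin} we may discard the terms with $\ell>W^{12}$ or $n\leq x/W^5$. For each remaining $\ell$, split $k$ into classes modulo $r$ and remove $k^{it}$ by partial summation. The variation of $k^{it}$ is $O(V^2\log W)$, so the total is $O(W^{O(1)-B}x)$.

For \eqref{eq:typeII}, put $K:=2x/N$ and $\delta:=W^{-C_2}$, where $C_2\geq\max(10,C_0)$ is so large that all the sequences $u(m\,\cdot)\overline{u(m'\,\cdot)}$ have complexity at most $1/\delta$. If $B$ and then $C$ are large enough, Lemma~\ref{lem:pairs} applies with $\delta^2$ in place of $\delta$. We claim that
\[
 \sum_{p\leq N}\log p\,\bigg|\sum_{m\leq K}\alpha(m)(\one_\PP u)(mp)\bigg|^2\ll\delta K^2N.
\]
If $\log N\leq1/\delta$, this follows from \eqref{eq:square}. Otherwise we expand the square and apply Lemma~\ref{lem:primes} to all but $\delta^2K^2$ pairs $m,m'$. This is allowed because the conditions $mn,m'n\in\PP$ define a progression whose common difference divides $r$. The claim follows, and Cauchy--Schwarz gives the required bound $O(\delta^{1/2}x)$.

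Finally, let $a(n)=\e(P(n))$ and $W:=\lceil\max(R,D)\rceil$. If $(P(n))_{n\leq x}$ is totally $W^{-B}$-equidistributed in $\R/\Z$, the argument above applies with $r=1$ and $b=0$. Otherwise the quantitative Leibman theorem gives $H\leq R^{O(1)}$. We then take $b=a$, which has level $O(H)$ modulo the denominator of $P$.
\end{proof}

\section{The bilinear inequality}\label{sec:bilinear}

Fix $R\in\mathcal R$ and the corresponding $b,r,V$. Put
\[
 U:=U_R,\qquad\rho:=\phi(r)/r,\qquad h:=V^{-3},
\]
and note that $e^{U/10}\geq V^{10}$. We give $\mathbb G:=(\Z/r\Z)^\times\times\R$ the product of the uniform probability measure and Lebesgue measure. Its dual group has the measure $(2\pi)^{-1}\sum_\chi\int\d t$.

For $z>0$, let $b_c(z):=b(n)$, where $n$ is the least integer with $n\geq z$ and $n\equiv c\pmod r$. This function vanishes for $z>x$ and has total variation at most $V$. Define on $\mathbb G$ the kernel
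\[
 \Phi(c,u):=e^u\sum_{\ell\mid r^\infty}f(\ell)b_{\ell c}(\ell e^u),\qquad
 \widehat\Phi(\chi,t):=\int_{\mathbb G}\Phi(c,u)\chi(c)e^{itu}.
\]
Thus
\begin{equation}\label{eq:kernel}
 \sum_{\ell\mid r^\infty}f(\ell)b(\ell n)=\frac{\Phi(n,\log n)}n\qquad\text{if }(n,r)=1.
\end{equation}

\begin{lem}\label{lem:transform}
Each function $\Phi(c,\cdot)$ has total variation at most $2xV/\rho$, and
\[
 \rho\,\widehat\Phi(\chi,t)=\one_{|t|\leq V^2}\,S(f_{\chi,t},a)+O(x/R).
\]
In particular, $\rho\|\widehat\Phi\|_\infty\leq\Delta+O(x/R)$.
\end{lem}

\begin{proof}
The term indexed by $\ell$ has variation at most $(V+1)x/\ell$, and $\sum_{\ell\mid r^\infty}1/\ell=1/\rho$. This proves the first assertion, and integration by parts settles the case $|t|>V^2$. For $|t|\leq V^2$ we compare
\begin{align*}
 \rho\,\widehat\Phi(\chi,t)&=\sum_{\ell\mid r^\infty}f(\ell)\sum_{c\bmod r}\chi(c)\,\frac1r\int_0^\infty z^{it}b_{\ell c}(\ell z)\,\d z,\\
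 S(f_{\chi,t},b)&=\sum_{\ell\mid r^\infty}f(\ell)\sum_{c\bmod r}\chi(c)\sum_{k\equiv c\bmod r}k^{it}b_{\ell c}(\ell k).
\end{align*}
Corresponding terms differ by $O(V+|t|L)$. The terms with $\ell>\sqrt x$ contribute $O(rx^{3/4})$ to either sum, by \eqref{eq:rankin}. Hence the difference is $O(x^{4/5})$, and we conclude by \eqref{eq:typeI}.
\end{proof}

We turn sequences into functions on $\mathbb G$ by averaging over short intervals, as in Gallagher's lemma \cite{Gallagher}. For $\alpha$ supported on the integers coprime to $r$, put
\[
 \widetilde\alpha(c,u):=\frac{\phi(r)}h\sum_{\substack{k\equiv c\bmod r\\u-h<\log k\leq u}}\frac{\alpha(k)}k,\qquad
 \alpha^*(\chi,t):=\kappa(t)\sum_k\frac{\alpha(k)\overline\chi(k)}{k^{1+it}},
\]
where $\kappa(t):=h^{-1}\int_0^he^{-itu}\,\d u$. Then $\alpha^*(\chi,t)=\int_{\mathbb G}\widetilde\alpha(c,u)\overline\chi(c)e^{-itu}$, so $\|\alpha^*\|_2=\|\widetilde\alpha\|_2$.

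If $|\alpha|\leq1$ and $\alpha$ is supported on $k\geq V^{10}$, then
\begin{equation}\label{eq:density-integers}
 |\widetilde\alpha|\leq\frac{\phi(r)}h\Big(\frac hr+V^{-10}\Big)\leq\rho\Big(1+\frac1V\Big).
\end{equation}
If $\beta$ is supported on primes $p\geq V^{10}$ and $|\beta(p)|\leq\log p$, then the Brun--Titchmarsh and Siegel--Walfisz theorems give, respectively,
\begin{equation}\label{eq:density-primes}
 \widetilde\beta(c,u)\ll1,\qquad|\widetilde\beta(c,u)|\leq1+O(1/L)\quad\text{for }u\geq\sqrt L.
\end{equation}

\begin{prop}\label{prop:block}
Let $U\leq v<v'\leq L-U$. Let $w:\R\to[0,1]$ equal $1$ on $[v-U/2,v']$ and be supported in a bounded interval $I\subset[U/4,\infty)$. Put
\[
 \alpha(k):=f(k)w(\log k)\one_{(k,r)=1},\qquad
 \beta(p):=f(p)(\log p)\one_{v\leq\log(x/p)<v'}.
\]
Then
\[
 |\Sigma(v,v')|\leq\|\widehat\Phi\,\alpha^*\|_2\|\widetilde\beta\|_2+O(x|I|/R).
\]
\end{prop}

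\begin{proof}
The primes lie in $O(|I|)$ intervals $(N/2,N]$ with $R^C\leq N\leq x/R^C$. By \eqref{eq:typeII} we may therefore replace $a$ by $b$.

Write $m=\ell k$ with $\ell\mid r^\infty$ and $(k,r)=1$. Since $k\leq x/p<e^{v'}$, inserting $w(\log k)$ changes only terms with $k<e^{-U/2}x/p$. For each $p$, the number of such terms is at most
\[
 \frac xp\sum_{\ell\mid r^\infty}\min\Big(\frac1\ell,e^{-U/2}\Big)\ll\frac xp\,re^{-U/4}\ll\frac x{pR}.
\]
Hence, by \eqref{eq:kernel},
\[
 \Sigma(v,v')=\sum_{k,p}\frac{\alpha(k)\beta(p)}{kp}\Phi(kp,\log kp)+O(x|I|/R).
\]

We replace $\Phi(kp,\log kp)$ by the average of $\Phi(kp,\log kp+u_1+u_2)$ over $u_1,u_2\in[0,h]$. To bound the error, fix $k$ and group the primes by their class modulo $r$ and by intervals of length $h$ for $\log p$. In each group $\sum|\beta(p)|/p\ll h/\phi(r)$, by \eqref{eq:density-primes}. The variation bound in Lemma~\ref{lem:transform} shows that the total error is
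\[
 \ll\sum_k\frac{|\alpha(k)|}k\cdot\frac{hxV}\rho\ll\frac{x|I|}R.
\]
After this replacement the sum is exactly
\[
 \int_{\mathbb G}\Phi\cdot(\widetilde\alpha*\widetilde\beta)
 =\frac1{2\pi}\sum_{\chi\bmod r}\int_\R\widehat\Phi(\chi,t)\alpha^*(\chi,t)\beta^*(\chi,t)\,\d t.
\]
Cauchy--Schwarz and Plancherel's theorem finish the proof.
\end{proof}

Take $w$ to be the indicator of $[v-U/2,v']$. The factor $1/\rho$ from Lemma~\ref{lem:transform} cancels the factor $\rho$ in \eqref{eq:density-integers}, and we get
\begin{equation}\label{eq:short-block}
 \Sigma(v,v')\ll U_R(\Delta+x/R)\qquad(U_R\leq v<v'\leq L-U_R,\ \ v'-v\leq U_R).
\end{equation}
For $R=R_*$ and $(v,v')=(y,L-y)$ we have $\|\widetilde\alpha\|_2\leq\rho(1+L^{-2})\sqrt L$ and $\|\widetilde\beta\|_2^2\leq L+O(\sqrt L)$. Hence
\begin{equation}\label{eq:long-block}
 |\Sigma(y,L-y)|\leq\big(1+O(L^{-1/2})\big)L\Delta+O(x/L).
\end{equation}

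\section{The Hal\'asz saving}\label{sec:halasz}

In this section $R=R_*$, so that $U=y$. For $\chi\pmod r$ and $\operatorname{Re}s>1$, put
\[
 E_\chi(s):=\exp\bigg(\sum_p\frac{f(p)\overline\chi(p)}{p^s}\bigg).
\]

\begin{lem}\label{lem:euler}
If $y\leq Z<Z'\leq\min(2Z,L-y)$, then
\[
 \Sigma(Z,Z')\ll\sup_{\chi\bmod r,\ t\in\R}\big|\widehat\Phi(\chi,t)E_\chi(1+1/Z+it)\big|+\frac{y^2}Z\Delta+\frac xL.
\]
\end{lem}

\begin{proof}
Fix a smooth $w_0:\R\to[0,1]$ which equals $1$ on $[1/2,2]$ and is supported in $[1/4,4]$. We apply Proposition~\ref{prop:block} with $w(u)=w_0(u/Z)$. Here $\|\widetilde\beta\|_2\ll\sqrt Z$. Let $Y:=e^{y/10}\geq V^{10}$, and let $\lambda(k)$ be the logarithm of the $Y$-smooth part of $k$. Write $\alpha=\alpha_1+\alpha_2$, where
\[
 \alpha_1(k):=\alpha(k)\frac{\lambda(k)^2}{\log^2k}.
\]

We first consider $\alpha_1$. We have $\lambda(k)=\sum_{p^j\mid k,\ p\leq Y}\log p$. Expanding the square, for $(c,r)=1$ and $u\geq y/4$ we get
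\[
 \sum_{\substack{k\equiv c\bmod r\\u-h<\log k\leq u}}\lambda(k)^2\ll\frac{he^u}ry^2+Y^2u^2\ll\frac{he^u}ry^2,
\]
because $Y^2r/h\leq Y^{12/5}\leq e^{24u/25}$. Thus $\|\widetilde\alpha_1\|_2\ll\rho y^2Z^{-3/2}$. By Lemma~\ref{lem:transform}, $\alpha_1$ contributes $O(y^2\Delta/Z+x/L)$.

We now consider $\alpha_2$. Let $F_1$ and $F_2$ be the Euler products of $f\overline\chi$ over $p\leq Y$ and $p>Y$. Then
\[
 \mathcal C_\chi(s):=\sum_k\frac{f(k)\overline\chi(k)(\log^2k-\lambda(k)^2)}{k^s}=2F_1'(s)F_2'(s)+F_1(s)F_2''(s).
\]
Let $\operatorname{Re}s=1+1/Z$, and factor $E_\chi=E_1E_2$ in the same way. On the disc $|z-s|\leq1/y$ we have $F_1(z)\ll|E_1(z)|\asymp|E_1(s)|$. Hence $F_1'(s)\ll y|E_1(s)|$. Also $F_2/E_2$ is the exponential of a function which is analytic and $O(Y^{-1/2})$ for $\operatorname{Re}z>3/4$. Put
\[
 \mathcal D_j(s):=\sum_{p>Y}\frac{f(p)\overline\chi(p)(\log p)^j}{p^s}.
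\]
Since $\mathcal D_1(s)\ll Z$ and $y\leq Z$, logarithmic differentiation of $F_2$ gives
\begin{equation}\label{eq:C-bound}
 \mathcal C_\chi(s)\ll|E_\chi(s)|\big(Z|\mathcal D_1(s)|+|\mathcal D_2(s)|+ZY^{-1/2}\big).
\end{equation}

Write $u^{-2}e^uw_0(u)=\int\psi(\tau)e^{-i\tau u}\,\d\tau$, where $\psi$ is a fixed Schwartz function. With $s_\tau:=1+(1+i\tau)/Z+it$, we have
\[
 \alpha_2^*(\chi,t)=\frac{\kappa(t)}{Z^2}\int_\R\psi(\tau)\,\mathcal C_\chi(s_\tau)\,\d\tau.
\]
Splitting the primes at $\log p=Z/(1+|\tau|)$ shows that $|E_\chi(s_\tau)|\ll(1+|\tau|)^2|E_\chi(s_0)|$. For each $\tau$, Plancherel's theorem and \eqref{eq:density-primes} give
\[
 \|\kappa\,\mathcal D_j(s_\tau)\|_2^2\ll\int_0^\infty u^{2j-2}e^{-2u/Z}\,\d u\ll Z^{2j-1}\qquad(j=1,2),
\]
where the norm is taken in $(\chi,t)$. Similarly $\|\kappa\|_2^2=\phi(r)/h\leq Y$. By \eqref{eq:C-bound} and Minkowski's inequality,
\[
 \|\widehat\Phi\,\alpha_2^*\|_2\ll Z^{-1/2}\sup_{\chi,t}|\widehat\Phi(\chi,t)E_\chi(s_0)|.
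\]
Multiplying by $\|\widetilde\beta\|_2$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:middle}
Let $\Delta'$ be either $(1+M)e^{-M}\Delta$ or $\max_{\chi,t}e^{-M_{\chi,t}/3}|S(f_{\chi,t},a)|$. Then
\[
 |\Sigma(y,L-y)|+y\Delta\ll L\Delta'+\frac{x\log L}L.
\]
\end{prop}

\begin{proof}
Averaging $M_{1,t}$ over $|t|\leq1$ gives $M\leq\log L+O(1)$. We also have $M_{\chi,t}\leq2\log L+O(1)$ for all $\chi,t$. Thus $y\Delta\ll L\Delta'$ in both cases.

We sum Lemma~\ref{lem:euler} over $Z=y,2y,4y,\dots$. The last two terms contribute $O(y\Delta+x(\log L)/L)$. For the first term, let $M_{\chi,t}(Z)$ be the part of $M_{\chi,t}$ with $p\leq e^Z$. Since $r\leq e^y$, Mertens' theorem gives
\begin{equation}\label{eq:E-size}
 |E_\chi(1+1/Z+it)|\asymp\rho Ze^{-M_{\chi,t}(Z)}\qquad(y\leq Z\leq L).
\end{equation}
By Lemma~\ref{lem:transform}, at a cost $O(x/L)$ for each $Z$ we may assume that $|t|\leq V^2\leq L^{8C}$ and replace $\rho\widehat\Phi(\chi,t)$ by $S(f_{\chi,t},a)$.

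In the half-plane $\operatorname{Re}s\geq1+1/L$, the function $E_\chi$ is analytic and $O(\rho L)$. On the boundary it is $O(\rho Le^{-M})$ for $|\operatorname{Im}s|\leq L^A$. Poisson's formula therefore gives
\[
 E_\chi(1+1/Z+it)\ll\rho Le^{-M}+\rho L^{1-A}\ll\rho Le^{-M}.
\]
Together with \eqref{eq:E-size}, this bounds the total by
\[
 \ll\Delta\sum_Z\min(Z,Le^{-M})\ll L(1+M)e^{-M}\Delta.
\]

For the second choice of $\Delta'$, use $M_{\chi,t}\leq M_{\chi,t}(Z)+2\log(L/Z)+O(1)$. This gives
\[
 Ze^{-M_{\chi,t}(Z)}\leq Ze^{-M_{\chi,t}(Z)/3}\ll Z^{1/3}L^{2/3}e^{-M_{\chi,t}/3},
\]
and $\sum_ZZ^{1/3}\ll L^{1/3}$.
\end{proof}

\section{The local factors}\label{sec:local}

Let $q$ be the denominator of $P$ and put $\mathcal B:=\max_jx^j|\beta_j|$. Then $H=q(1+\mathcal B)$, and $(u_1,\dots,u_d,q)=1$ by minimality.

\begin{prop}\label{prop:local}
We have $\mathfrak I\ll(1+\mathcal B)^{-1/(d+1)}$ and $\mathfrak G\ll q^{-1/(d+1)}$. If $P(X)=\alpha X^d$ with $d\geq3$, both bounds hold with $1/d$ in place of $1/(d+1)$.
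\end{prop}

The exponent $1/(d+1)$ for mixed sums to prime power moduli is due to Cochrane and Zheng \cite{CZ}. We need the constant $1$ at all large primes, so we give a proof, based on Hua's classical recursion. We write complete sums as integrals with respect to the Haar probability measure on $\Z_p$.

\begin{lem}\label{lem:mixed}
Let $k\geq1$, and let $Q\in\Z[X]$ have degree at most $d$, with $Q(0)=0$ and $Q\not\equiv0\pmod p$. For a character $\chi$ of $\Z_p^\times$, put
\[
 G:=\int_{\Z_p^\times}\chi(z)\e(Q(z)/p^k)\,\d z.
\]
Then $G\ll p^{-k/(d+1)}$. If $p$ is large in terms of $d$, then $|G|\leq p^{-k/(d+1)}$, and moreover $|G|\leq dp^{-k/d}$ if the conductor of $\chi$ is less than $p^k$.
\end{lem}

\begin{proof}
We may assume that the conductor divides $p^k$, since otherwise $G=0$. There is an integer $\theta$ such that $\chi(z)=\e(\theta\log z/p^k)$ on $1+p\Z_p$, or on $1+4\Z_2$ if $p=2$. Near a unit $\xi$, the integrand is therefore $\chi(\xi)\e(F(z)/p^k)$, where
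\[
 F(z):=Q(z)+\theta\log(z/\xi),\qquad F'(z)=N(z)/z,\qquad N(X):=XQ'(X)+\theta.
\]

Suppose first that $p$ is bounded. Let $\delta(z)$ be the minimum of $1$ and the distance from $z$ to the roots of $N$ in $\overline{\mathbb Q}_p$. Some coefficient of $N$ has $p$-adic absolute value $\gg1$, so $|F'(z)|_p\gg\delta(z)^d$. On the open disc of radius $\delta(z)$ about $z$, the value $|F'|_p$ is constant. Choose $i$ with $p^{-3}\delta(z)<p^{-i}\leq p^{-2}\delta(z)$. By Cauchy's inequalities,
\[
 F(z+p^iw)=F(z)+F'(z)p^i\big(w+pJ(w)\big)
\]
for a convergent power series $J$ with coefficients in $\Z_p$. The map $w\mapsto w+pJ(w)$ preserves measure on $\Z_p$. Hence the ball $z+p^i\Z_p$ contributes zero if $|F'(z)p^i|_p>p^{-k}$. Since $\delta$ is constant on each such ball, any two of them are equal or disjoint. The remaining points have $\delta(z)\ll p^{-k/(d+1)}$, and they form a set of measure $O(p^{-k/(d+1)})$.

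Now let $p$ be large. We claim that if $T\in\Z_p[w]$ and its reduction modulo $p$ has degree between $1$ and $\nu\leq d+1$, then
\begin{equation}\label{eq:pure}
 \bigg|\int_{\Z_p}\e(T(w)/p^k)\,\d w\bigg|\leq p^{-k/\nu}\qquad(k\in\Z),
\end{equation}
and that the integral vanishes if $\nu=1$ and $k\geq1$. This is trivial for $k\leq0$. For $k=1$ it follows from Weil's bound $(\nu-1)p^{-1/2}$. For $k\geq2$, let $\mu\geq0$ be the multiplicity of $\xi$ as a root of $T'$ modulo $p$. The Taylor coefficient of order $\mu+1$ at $\xi$ is a unit. Hence
\[
 T(\xi+pw)-T(\xi)=p^\sigma T_\xi(w),\qquad1\leq\sigma\leq\mu+1,
\]
where the reduction of $T_\xi$ has degree between $1$ and $\mu+1$. By induction, the class of $\xi$ contributes zero if $\mu=0$, and otherwise at most
\[
 p^{-1-(k-\sigma)/(\mu+1)}\leq p^{-k/(\mu+1)}.
\]
The multiplicities sum to at most $\nu-1$. For $\nu\geq2$, either there is a single root of multiplicity $\nu-1$, or the total is at most $(\nu-1)p^{-k/(\nu-1)}\leq p^{-k/\nu}$. This proves the claim.

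For $k\geq2$ the same step applies to $F$, with $\mu$ the multiplicity of $\xi$ as a root of $N$ modulo $p$. Indeed, the terms of $F(\xi+pw)$ of degree greater than $d+1$ are divisible by $p^{d+2}$, and we may truncate the series to a polynomial. The multiplicities now sum to at most $d$, so $|G|\leq p^{-k/(d+1)}$. If the conductor is less than $p^k$, then $p\mid\theta$. The multiplicities of the unit roots then sum to at most $d-1$, and $|G|\leq dp^{-k/d}$.

For $k=1$, Weil's bounds give $|G|\leq dp^{-1/2}$, and $|G|\leq(d-1)p^{-1/2}+p^{-1}$ for principal $\chi$. These suffice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Modulo $\Z[X]$, write $P_0=\sum_{p^m\Vert q}Q_p/p^m$, where each $Q_p$ is as in Lemma~\ref{lem:mixed}. Write also $\chi=\prod_p\chi_p$. For $\ell=\prod_pp^{v_p}$, the Chinese remainder theorem gives
\begin{equation}\label{eq:CRT}
 \frac1q\sum_{c\bmod q}\chi(c)\e(P_0(\ell c))=\prod_{p\mid q}\overline{\chi_p}(\ell/p^{v_p})\,G_{p,v_p},
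\end{equation}
where $G_{p,v}:=\int_{\Z_p^\times}\chi_p(z)\e(Q_p(p^vz)/p^m)\,\d z$. Put $\mathfrak G_p:=\sum_{v\geq0}p^{-v}|G_{p,v}|$. It is enough to show that $\mathfrak G_p\ll p^{-m/(d+1)}$, with implied constant $1$ for large $p$.

The denominator of $Q_p(p^vX)/p^m$ is at least $p^{m-dv}$. Thus Lemma~\ref{lem:mixed} gives
\[
 p^{-v}|G_{p,v}|\ll p^{-(m+v)/(d+1)},
\]
with constant $1$ for large $p$. This settles the bounded primes. If $p$ is large and $\chi_p$ is primitive modulo $p^m$, only $v=0$ contributes. If $p$ is large and $\chi_p$ is imprimitive, then
\[
 \mathfrak G_p\leq dp^{-m/d}+\sum_{v\geq1}p^{-(m+v)/(d+1)}\leq p^{-m/(d+1)}.
\]

Suppose now that $Q_p=uX^d$ with $d\geq3$. If $k:=m-dv\geq1$, orthogonality gives
\[
 G_{p,v}=\sum_{\psi^d=\chi_p}\int_{\Z_p^\times}\psi(z)\e(uz/p^k)\,\d z.
\]
There are at most $2d$ such Gauss integrals, each of modulus at most $p^{-k/2}$. Hence $p^{-v}|G_{p,v}|\leq2dp^{-m/d-k/6}$. The terms with $dv\geq m$ contribute $p^{-\lceil m/d\rceil}$ if $\chi_p$ is principal, and zero otherwise. Thus $\mathfrak G_p\ll p^{-m/d}$. For large $p$ the constant is $1$, unless $\chi_p$ is principal and $d\mid m$. In that case $k\geq d$ while each $\psi$ has conductor at most $p$. The Gauss integrals then vanish, and $\mathfrak G_p=p^{-m/d}$.

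To estimate $\mathfrak I$, we may assume that $\mathcal B\geq1$. On $[2^{-v-1},2^{-v}]$ substitute $s=2^{-v}e^u$. Up to a constant, the phase becomes
\[
 \varphi(u)=\frac{tu}{2\pi}+\sum_{j=1}^d\gamma_je^{ju},\qquad\max_j|\gamma_j|\geq2^{-vd}\mathcal B.
\]
The matrix $(j^i)$ with $2\leq i\leq d+1$ and $1\leq j\leq d$ is invertible, and the derivatives of $\varphi$ are polynomials in $e^u$. So the range splits into $O(1)$ intervals, on each of which $|\varphi^{(i)}|\gg2^{-vd}\mathcal B$ for a fixed $2\leq i\leq d+1$. Van der Corput's lemma gives
\[
 \mathfrak I\ll\sum_{v\geq0}2^{-v}(2^{-vd}\mathcal B)^{-1/(d+1)}\ll\mathcal B^{-1/(d+1)}.
\]
For a monomial we may always take $i=2$. When $d\geq3$ this gives
\[
 \mathfrak I\ll\sum_{v\geq0}2^{-v}\min\big(1,(2^{-vd}\mathcal B)^{-1/2}\big)\ll\mathcal B^{-1/d}.\qedhere
\]
\end{proof}

\section{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:halasz}]
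Let $2\leq K\leq\sqrt L$. We cover $[\log K,y)$ and $[L-y,L-\log K)$ by the intervals $[U_R,2U_R)$ and $[L-2U_R,L-U_R)$, where $R\in\mathcal R$ and $K^{1/(200C)}<R<R_*$. If $\log K<U_2$, two intervals of bounded length are left over, and we estimate them trivially. Since $\sum_RU_R\ll y$, the bound \eqref{eq:short-block} gives, with $c_0:=1/(400C)$,
\begin{equation}\label{eq:edges}
 \Sigma(\log K,L-\log K)=\Sigma(y,L-y)+O(y\Delta+xK^{-c_0}).
\end{equation}
Taking $K=2$ and using \eqref{eq:MV}, we obtain
\[
 L\,S(f,a)=\Sigma(y,L-y)+O(y\Delta+x).
\]
Now \eqref{eq:main} follows from \eqref{eq:long-block}, while \eqref{eq:halasz} and \eqref{eq:pointwise} follow from Proposition~\ref{prop:middle}.

For \eqref{eq:inverse} we return to \eqref{eq:identity}, and write $\mathcal S=\mathcal S(a)$. By \eqref{eq:edges} and Proposition~\ref{prop:middle}, the primes $K<p\leq x/K$ contribute
\[
 \ll L(1+M)e^{-M}\mathcal S+xK^{-c_0}.
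\]
For $p>x/K$ we replace $\log p$ by $L$, at a cost $O(x(\log K)^2/L)$. This produces the main term.

In the second sum of \eqref{eq:identity}, we replace $v=\log(x/n)$ by $\max(0,\min(v,2\log K-v))$, at a cost $O(x(\log K)/K)$. This tent function has the form $\int\psi(\tau)e^{i\tau v}\,\d\tau$ with $\int|\psi|=\log K$. Since $f(n)n^{-i\tau}$ is multiplicative, the resulting sum has modulus at most $\mathcal S\log K$.

In the third sum, the inner sum has modulus at most $x/p^j$. It also equals $S(f_1,a)-S(f_0,a)$, where $f_0$ and $f_1$ agree with $f$ away from $p$, and $f_0(p^i)=0$ and $f_1(p^i)=\one_{i=j}$ for $i\geq1$. So its modulus is at most $2\mathcal S$. We use this bound for $p^j\leq K$ and the first one for $p^j>K$, where only $j\geq2$ contributes. The total is $O(K\mathcal S+xK^{-1/3})$. Dividing by $L$ and using $K/L\leq1/K$ proves \eqref{eq:inverse}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asymptotic} and Theorem~\ref{thm:weyl}]
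Let $a(n)=\e(P(n))$. Taking $f(p)=\overline{a(p)}$ for $x/2<p\leq x$, and $f=0$ at all other prime powers, shows that $\mathcal S(a)\gg x/L$.

If $H>L^{4C}$, then $b=0$ and $\Phi=0$ for every $R\in\mathcal R$. Summing Proposition~\ref{prop:block} over the intervals used above gives $S(f,a)\ll x/L$. Also $\mathfrak I\mathfrak G\ll1/L$ by Proposition~\ref{prop:local}. The corollary follows in this case.

If $H\leq L^{4C}$, Theorem~\ref{thm:main} holds with $q$ the denominator of $P$. Each $f_{\chi,t}$ occurring there can be written in the same form with a character modulo $q$, after changing $f$ at the primes dividing $q$. For $\chi\pmod q$ and $|t|\leq L^A$, comparing sums with integrals as in Lemma~\ref{lem:transform} gives
\[
 S(f_{\chi,t},a)=x^{1+it}\int_0^1s^{it}\e(P_1(xs))\,\d s\sum_{\ell\mid q^\infty}\frac{f(\ell)}{\ell^{1+it}q}\sum_{c\bmod q}\chi(c)\e(P_0(\ell c))+O(x^{4/5}).
\]
Thus $\Delta\leq\mathfrak I\mathfrak Gx+O(x^{4/5})$, which proves the upper bound. For the lower bound, \eqref{eq:CRT} shows that the sum over $\ell$ factors over the primes dividing $q$. We can choose unimodular values $f(p^v)$ so that all the terms in each factor have the same argument. For $|t|>L^A$ the integral is $O(H/|t|)=O(1/L)$, and $\mathfrak G\leq1$. Hence $\mathcal S(a)\geq\mathfrak I\mathfrak Gx-O(x/L)$. This proves the corollary, and the bounds in Theorem~\ref{thm:weyl} follow from Proposition~\ref{prop:local}.

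It remains to show that the exponents are optimal. If $P=P_0$ has coefficients with least common denominator $q$ and $x\geq q^2$, then $H=q$. Take $q=p^{d+1}$ with $p$ large, and a character $\chi\pmod q$ with $\chi(z)=\e(\log z/q)$ on $1+p\Z_p$. Let $P=Q/q$, apart from its constant term, where
\[
 Q(X)\equiv\sum_{j=1}^d\frac{(1-X)^j}j\pmod q.
\]
In the proof of Lemma~\ref{lem:mixed} we then have $N(X)\equiv(1-X)^d$, so only the class $1\pmod p$ contributes. On this class $Q(z)+\log z\equiv0\pmod q$. Therefore
\[
 |S(\chi,a)|=\frac x{q^{1/(d+1)}}+O(q).
\]
Similarly, $f\equiv1$ and $P(X)=X^d/q$ with $q=p^d$ give the sum $x/q^{1/d}+O(q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
We replace each $\alpha_j$ by $u_j/q$, at a cost $O(1)$. The terms $n\leq3q^2$ contribute $O(\log2q)$. At every larger scale the height equals $q$. By Theorem~\ref{thm:weyl} and partial summation, the remaining terms contribute
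\[
 \ll\frac{\log x}{q^{1/(d+1)}}+\log\log x.
\]
The last term is $O(\log q)$ if $q>\log x$, and is absorbed by the first term otherwise.
\end{proof}

\end{document}
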